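\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\UUU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\jet}{\mathfrak{j}}
\newcommand{\cn}{\mathfrak{m}}
\DeclareMathOperator{\Sup}{Sup}
\DeclareMathOperator{\Osc}{Osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\numberwithin{equation}{section}

\begin{document}

\title[Maximal entropy for generic geodesic flows]{Finitely many measures of maximal entropy for generic geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
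If the geodesic flow of a closed surface has positive topological entropy, then it has finitely many ergodic measures of maximal entropy, all of them hyperbolic. Both conclusions can fail in higher dimensions. We show that on any closed manifold, a $C^\infty$-generic metric either has zero entropy or satisfies both conclusions. No assumption is made on curvature or conjugate points. The main step is an entropy gap: for almost every conformal perturbation of any metric, if the entropy is positive, then smooth discs of dimension less than $\dim M-1$ carry less entropy than the whole flow. The gap is an open condition. It implies strong positive recurrence and a lower bound of Margulis type on the number of closed geodesics.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $d+1\ge2$ and $g$ a $C^\infty$ Riemannian metric on $M$. Write $h=h(g)$ for the topological entropy of the geodesic flow. Measures of maximal entropy exist by a theorem of Newhouse \cite{Ne}, and we study how many there are and whether they are hyperbolic.

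In negative curvature, uniqueness follows from expansivity and specification \cite{Bo,Fr}, and Knieper proved it for rank one manifolds of non-positive curvature \cite{Kn}. Climenhaga and Thompson \cite{CT} showed that Bowen's method tolerates failures of expansivity and specification, provided that the orbit segments responsible carry less than full entropy. Their criterion has been applied in non-positive curvature \cite{BCFT} and to a class of manifolds without conjugate points \cite{CKW}. In these applications the entropy gap is either assumed or derived from the geometry.

For general metrics, the known results depend strongly on the dimension. On a surface, Ruelle's inequality makes every ergodic measure of positive entropy hyperbolic, and when $h>0$ there are finitely many ergodic measures of maximal entropy \cite{Za,BCLLY}. This builds on the work of Buzzi, Crovisier and Sarig on surface diffeomorphisms \cite{BCS1,BCS2}. In higher dimensions, symbolic dynamics describes those measures of maximal entropy which are hyperbolic \cite{ALP,LMN,BCLLY}, but does not show that there are any. For diffeomorphisms, Burguet, Liao and Tong \cite{BLT} obtain finiteness when the entropy exceeds the second largest growth rate of the exterior powers of the derivative. Some hypothesis is needed: the product of a hyperbolic surface with a circle has uncountably many ergodic measures of maximal entropy, and none is hyperbolic. To our knowledge, for $\dim M\ge3$ it was not known whether such behavior can persist on an open set of metrics with positive entropy.

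In this paper we show that it cannot, because an entropy gap holds for generic metrics. The gap is expressed using Buzzi's dimensional entropies $h_k$, which count the orbits starting from a smooth $k$-dimensional disc \cite{Bu}. It reads $h_{d-1}<h$, and is the form that his entropy-hyperbolicity condition takes for geodesic flows. We prove that $h_k<h$ by induction on $k<d$, for a random conformal perturbation of a given metric. The main points are as follows.
\begin{enumerate}
\item If $h_{k-1}<h$, then the orbit segments along which a $k$-disc is not uniformly expanded are exponentially rare (\S\ref{sec:exp}). The use of lower-dimensional growth to control degenerate parts of a disc also appears in \cite{Bu,BOB,BLT}.
\item Given many long geodesics, each usually passes through a very small ball which the others avoid. The exceptions repeat one another, and so have less entropy. This lets us replace sums over orbits of one metric by averages over independent perturbations (\S\ref{sec:random}).
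\item We weight the volume of a $k$-disc by the $t$th power of the length of a normal vector. An integration by parts shows that this weighted volume is insensitive to small changes of the disc (\S\ref{sec:smoothing}). When $\operatorname{Im}t$ is large, a small change of the normal vector reverses its sign, so its growth rate is less than $h$. By analyticity, the same holds for some real $t>0$.
\item If $k<d$, the symplectic structure prevents all normal vectors from being contracted. The weight can then be dropped, and $h_k<h$ follows (\S\ref{sec:gap}).
\end{enumerate}
The idea that generic branching acts like noise on neutral directions is found in the work of Dolgopyat \cite{Do} and Tsujii \cite{Ts}. Our integration by parts is of the kind introduced by Bismut \cite{Bi}, our norms resemble those of Gou\"ezel and Liverani \cite{GL}, and our local perturbations are of the type used in \cite{KT,Co}.

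We now state the main result, referring to \S\ref{sec:defs} for definitions. The space of metrics has the $C^\infty$ topology.

\begin{thma}\label{thm:main}
Let $M$ be a closed connected manifold of dimension at least two. There is an open set $\UUU$ of metrics with positive entropy such that $\UUU\cup\{g : h(g)=0\}$ is a dense $G_\delta$, and the geodesic flow of every $g\in\UUU$ has the following properties:
\begin{enumerate}[label=\textup{\textbf{(\Roman*)}}]
\item\label{I} every ergodic measure with entropy close enough to $h(g)$ is hyperbolic, and the flow is strongly positively recurrent;
\item\label{II} there are finitely many ergodic measures of maximal entropy, and each is Bernoulli up to a period;
\item\label{III} there is $C>0$ such that, for all large $T$, at least $Ce^{h(g)T}/T$ prime closed geodesics have length at most $T$;
\item\label{IV} the topological entropy is continuous at $g$.
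\end{enumerate}
\end{thma}

If every metric on $M$ has positive entropy, then $\UUU$ is open and dense. This is the case when $\pi_1(M)$ has exponential growth, and when $M$ is simply connected and rationally hyperbolic \cite{Pa}. On any $M$, a $C^2$-open and $C^2$-dense set of metrics has positive entropy by Contreras \cite{Co}, and $\UUU$ is $C^\infty$-dense in that set. We prove finiteness and not uniqueness, and we do not consider other potentials.

\subsection*{Structure of the paper}
In \S\ref{sec:defs} we give definitions and deduce Theorem \ref{thm:main} from two more precise results, Theorems \ref{thm:random} and \ref{thm:gap}. The deterministic and probabilistic estimates are in \S\ref{sec:exp} and \S\ref{sec:random}. Theorem \ref{thm:random} is proved in \S\ref{sec:gap}, apart from one proposition which is proved in \S\ref{sec:smoothing}. Theorem \ref{thm:gap} is proved in \S\ref{sec:spr}.

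\section{Definitions}\label{sec:defs}

\subsection{Geodesic flows}
Let $X$ be the bundle of oriented directions in $T^*M$, and $\xi\subset TX$ its contact distribution, which has rank $2d$. Neither depends on the metric. A metric $g$ determines a contact form $\alpha$ with kernel $\xi$, whose Reeb flow $(f_t)$ is the geodesic flow. We write $f=f_1$, and $\pi\colon TX\to\xi$ for the projection along the flow direction. The derivative $Df$ commutes with $\pi$, and preserves $\alpha$ and the symplectic form $d\alpha|_\xi$. The flip $p\mapsto-p$ conjugates $f_t$ to $f_{-t}$.

Fix a flip-invariant Riemannian metric on $X$ and an isometric embedding $X\subset\RR^D$. We regard bundles over $X$ as submanifolds of Euclidean spaces in the resulting way. Choose $\Lambda\ge1$ with $\|Df_t\|\le e^{\Lambda|t|}$ for all metrics under consideration. For a linear map $A$ we write $\cn(A)=\min_{|v|=1}|Av|$.

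\subsection{Dimensional entropies}
Given a scale $\rho>0$, an \emph{$n$-tube} is a subset of $X$ of diameter at most $\rho$ in the Bowen metric $\sup_{0\le t\le n}d(f_tx,f_ty)$. Let $S(Z,n)$ be the least number of $n$-tubes covering $Z$. Let $Q=[-\frac12,\frac12]^k$. A \emph{unit $k$-disc of class $q$} is a $C^q$ map defined on $Q$ whose derivatives of orders $1,\dots,q$ have operator norm at most $1$. Put
\[
h_k=\lim_{q\to\infty}\lim_{\rho\to0}\varlimsup_{n\to\infty}\frac1n\log\sup_x S(x(Q),n),
\]
where $x$ ranges over unit $k$-discs of class $q$ in $X$. This is the uniform $k$-dimensional entropy of $f$ from \cite{Bu}. We have $0=h_0\le h_1\le\dots\le h$.

Most of our estimates involve a time $n$, a class $q$ and a scale $\rho$. We write $a\lesssim b$ if, for every $\eps>0$, we have $a\le e^{\eps n}b$ when first $q$ is taken large enough, then $\rho$ small enough, and then $n$ large enough. The thresholds are uniform in the discs involved. For example, $S(X,n)\lesssim e^{hn}$. Positive constants $c,C$ in exponents may change from line to line, but \emph{do not depend on $q$ or $\rho$}. Constants implied by $O(\cdot)$ may depend on both.

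\subsection{Strong positive recurrence}
An ergodic measure is \emph{hyperbolic} if its Lyapunov exponents on $\xi$ are non-zero. The \emph{Pesin block} with constants $(\chi,\eps,C)$ is the set of $x$ along whose orbit there is an invariant splitting $\xi=E^s\oplus E^u$ with
\[
\|Df_t|E^s(f_ax)\|,\ \|Df_{-t}|E^u(f_ax)\|\le Ce^{-\chi t+\eps|a|}\qquad(t\ge0,\ a\in\RR).
\]
Following \cite{BCS2}, the flow is \emph{strongly positively recurrent} if there is $\chi>0$ with the following property. For every $\eps>0$ there are $C$ and $h_*<h$ such that the measure of this block is bounded away from $0$ over all ergodic measures with entropy greater than $h_*$. A measure is \emph{Bernoulli up to a period} if the flow is isomorphic to a Bernoulli flow, or to the product of one with a rotation flow on a circle.

\subsection{Random metrics}\label{sec:model}
Fix a metric $g_0$. Rescaling multiplies $h$ and all $h_k$ by the same factor, so we assume that its injectivity radius exceeds $20$. Put
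\[
r_n=e^{-n^{1/3}},\qquad \eta_n=e^{-n^{1/2}}.
\]
For each $n$ choose a maximal $r_n$-separated subset of $(M,g_0)$, and call its points \emph{cells of level $n$}. For each such cell $\cc$, choose $\vartheta_\cc\colon M\to[0,1]$ equal to $1$ on $B(\cc,4r_n)$ and supported in $B(\cc,5r_n)$, with derivatives of order $i$ of size $O(r_n^{-i})$. Let $P_{\cc,1},\dots,P_{\cc,m}$ be the monomials of degree at most $20$ in normal coordinates at $\cc$. Define
\begin{equation}\label{eqn:model}
g=e^{2\omega}g_0,\qquad \omega=\sum_{n\ge n_0}\eta_n\sum_{\cc\text{ of level }n}\vartheta_\cc\sum_{i=1}^m\beta_{\cc,i}P_{\cc,i},
\end{equation}
where the $\beta_{\cc,i}$ are independent, with a common smooth density compactly supported in $(-1,1)$. Since $\sum_n\eta_nr_n^{-i}<\infty$ for every $i$, these metrics form a $C^\infty$-bounded family, which shrinks to $g_0$ as $n_0\to\infty$. We take $n_0$ so large that they are all $C^2$-close to $g_0$, with injectivity radius greater than $10$.

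\subsection{Main results}

\begin{theorem}\label{thm:random}
For every $g_0$, almost every metric \eqref{eqn:model} satisfies $h=0$ or $h_{d-1}<h$.
\end{theorem}

\begin{theorem}\label{thm:gap}
The set $\UUU=\{g: h_{d-1}(g)<h(g)\}$ is open, and every $g\in\UUU$ satisfies \ref{I}--\ref{IV}.
\end{theorem}

The entropy is upper semicontinuous in the $C^\infty$ topology \cite{Yo2,Ne}, so $\{h=0\}$ is a $G_\delta$, and hence so is $\UUU\cup\{h=0\}$. This set is dense by Theorem \ref{thm:random}, even within each conformal class. Thus Theorem \ref{thm:main} follows from these two results.

\section{Reparametrizations and obstructions to expansion}\label{sec:exp}

The results of this section hold for every smooth metric. Fix $1\le k\le d$.

\subsection{Framed discs and their pieces}
Let $Y$ be the compact manifold of triples $(x,E,z)$, where $E\subset\xi_x$ is a $k$-plane and $z\in\xi_x$ is a unit vector orthogonal to $E$. Define a diffeomorphism of $Y\times\RR$ by
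\[
F(x,E,z,s)=\bigl(fx,\ Df\,E,\ v/|v|,\ s+\log|v|\bigr),
\]
where $v$ is the component of $Df\,z$ orthogonal to $Df\,E$. A \emph{framed disc} is a map $\sigma=(x,E,z,s)\colon Q\to Y\times\RR$ such that $\pi Dx(u)\RR^k\subset E(u)$ for all $u$. This property is preserved by $F$ and by reparametrization. We write $F^j\sigma=(x_j,E_j,z_j,s_j)$, and we denote by
\[
N_{j,j'}\colon \xi/E_j\to\xi/E_{j'}
\]
the map induced by $Df^{j'-j}$. Thus $e^{s_{j'}-s_j}=|N_{j,j'}z_j|$.

We use the Yomdin--Gromov algebraic lemma \cite{Yo2,Gr} in the following form \cite{KPV}. A compact semialgebraic subset of the unit cube, of pure dimension $k$, is the union of boundedly many unit $k$-discs of class $q$, whose restrictions to the interior of $Q$ are embeddings with disjoint images. The bound depends only on $q$ and the complexity of the set.

\begin{lemma}\label{lem:yomdin}
Let $\sigma$ be a unit disc in $Y\times\RR$. For every $n$ there is a finite family of maps $\theta\colon Q\to Q$, called the \emph{pieces at time $n$}, such that:
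\begin{enumerate}
\item the maps $\theta$ are injective on the interior of $Q$, and their images cover $Q$ and overlap in null sets;
\item $\theta$ and $F^j\sigma\theta$ are unit discs for $0\le j\le n$;
\item each $n$-tube meets $\lesssim1$ of the sets $x\theta(Q)$.
\end{enumerate}
The same holds for discs of any dimension under a smooth diffeomorphism of a compact manifold, uniformly over $C^\infty$-bounded families.
\end{lemma}

\begin{proof}
Apart from disjointness, the last statement is Yomdin's theorem \cite{Yo2,Gr}. We recall its inductive step, for $f$, to check disjointness; see also \cite[\S2]{BLT}. Fix a large $T$. If $\rho$ is small and the derivatives of a disc $x$ are at most $\rho$, then those of $\rho^{-1}f^Tx$ are $O(e^{\Lambda T})$. Here and in the rest of this paragraph the implied constants are independent of $T$. Cut $Q$ into $O(e^{k\Lambda T/q})$ cubes on each of which, after rescaling, $\rho^{-1}f^Tx$ is within $C^q$ distance $1$ of a polynomial $P$ of degree less than $q$. Cut each cube according to the half-open lattice cube containing $P(u)$. Apply the algebraic lemma to the graph of $P$ over the closure of the interior of each part. After a bounded subdivision, we obtain a tiling of $Q$ by maps $\theta$ for which the derivatives of $f^Tx\theta$ are at most $\rho$. A set of diameter $\rho$ meets $O(e^{k\Lambda T/q})$ of the images. Iterating, and subdividing once more to account for intermediate times, gives the statement.

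For $Y$ we must also show that the preimage of an $n$-tube of $X$ is covered by $\lesssim1$ Bowen balls of $F$ of a given radius. Over a fixed point $x$, the maps $F^j$ between fibers of $Y$ are semialgebraic with complexity independent of $j$. Hence the preimages of a fixed cubical grid under $F^0,\dots,F^T$ cut the fiber into $T^{O(1)}$ sets. By uniform continuity, the preimage of a small ball in $X$ is covered by $T^{O(1)}$ Bowen balls of order $T$. Taking $T$ large and concatenating proves the claim. Finally, $s_j-s$ is a Birkhoff sum of a smooth function on $Y$, so a subdivision into $O(n^k)$ cubes controls the last coordinate.
\end{proof}

Given a unit disc $x$ in $X$, we say that $Z\subset Q$ has \emph{deficit $\Delta$ at time $n$} if
\[
S(x(Z),n)\lesssim e^{hn-\Delta}.
\]
In this case $\lesssim e^{hn-\Delta}$ pieces meet $Z$, and $Z$ has the same deficit at later times. Each piece lies in $O(1)$ tubes. Consequently, if for every piece $\theta$ at time $j$ the set $\theta^{-1}Z$ has deficit $\Delta$ at time $T$ for the disc $x_j\theta$, then $Z$ has deficit $\Delta$ at time $j+T$.

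\subsection{Degenerate points and slow points}

\begin{lemma}\label{lem:degenerate}
If $h_{k-1}<h$, there is $c>0$ such that for every unit $k$-disc $x$ the set
\[
\{u : \cn(\pi Dx(u))\le e^{-n}\ \text{ or }\ d(u,\partial Q)\le e^{-n}\}
\]
has deficit $cn$ at time $n$.
\end{lemma}

\begin{proof}
After a bounded subdivision, $x$ lies in a flow box. Let $\bar x$ be its projection along the flow to a local section. Cut $Q$ into $O(e^{kn/(q-1)})\lesssim1$ cubes on which $\bar x$ is within $e^{-n}$ in $C^1$ of a polynomial $P$ of degree less than $q$. The degenerate points are sent within $e^{-n}$ of the set
\[
Z=P\bigl(\{\cn(DP)\le O(e^{-n})\}\bigr).
\]
It is semialgebraic of bounded complexity, and its $k$-volume is $O(e^{-n})$.

Partition $Z$ into a set of dimension less than $k$ and boundedly many semialgebraic $k$-manifolds, on each of which some coordinate projection to $\RR^k$ has derivative with bounded inverse. Let $Z'$ be the union of the first set and the frontiers of these manifolds. If a point of $Z$ is at distance $\delta$ from $Z'$, then straight segments of length comparable to $\delta$ lift to its manifold, so the volume of $Z$ is at least a constant times $\delta^k$. Thus $Z$ lies within $O(e^{-n/k})$ of $Z'$, and $Z'$ is covered by $O(1)$ unit $(k-1)$-discs.

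Translate these discs along the flow by $O(1)$ suitably dense times, and add the faces of $x$. Up to time $T=n/(2k\Lambda)$, the orbit of every point under consideration stays within $\rho/3$ of an orbit starting on one of the resulting $(k-1)$-discs. So these points lie in $\lesssim e^{h_{k-1}T}$ tubes of order $T$, which gives the deficit $(h-h_{k-1})T$.
\end{proof}

\begin{lemma}\label{lem:slow}
If $h_{k-1}<h$, there are $c,\chi>0$ such that for every framed unit $k$-disc the set $\{u:\cn(Df^n|E(u))\le e^{\chi n}\}$ has deficit $cn$ at time $2n$.
\end{lemma}

\begin{proof}
Take a rational $0<\chi<\min\{1,(h-h_{k-1})/8\}$. The hyperplanes of a grid of mesh $e^{-4\chi n}$ in $Q$ form $O(e^{4\chi n})$ unit $(k-1)$-discs. Hence the union of the pieces at time $n$ which meet the grid has deficit $(h-h_{k-1})n/2$.

Any other piece $\theta$ has diameter $O(e^{-4\chi n})$. Since $\|D^2\theta\|\le1$, interpolation gives $\|D\theta\|=O(e^{-2\chi n})$. Now $\pi D(x_n\theta)=Df^n\circ\pi Dx\circ D\theta$, and $\pi Dx$ takes values in the $k$-plane $E$. At a point where $\cn(Df^n|E)\le e^{\chi n}$ we therefore have $\cn(\pi D(x_n\theta))=O(e^{-\chi n})$. Apply Lemma \ref{lem:degenerate} to $x_n\theta$, with $\chi n/2$ in place of $n$.
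\end{proof}

\section{Sums over orbits of a random metric}\label{sec:random}

We use the cells of level $n$ to study orbit segments of length $n$. Write $r=r_n$ and $\eta=\eta_n$, and let $\beta_\cc\in[-1,1]^m$ be the vector of coefficients of a cell $\cc$. Deterministic bounds in this section are uniform over the family \eqref{eqn:model}.

\subsection{The effect of one cell}

\begin{lemma}\label{lem:control}
Let $n$ be large. Suppose that the geodesic $\gamma\colon[0,1]\to M$ determined by $x\in X$ meets $B(\cc,3r)$ and has its endpoints outside $B(\cc,5r)$. Let $v\in\xi_x$ be a unit vector. Then the map $\beta_\cc\mapsto(fx,Df\,v)$ into the total space of $\xi$ is a submersion, and its derivative has a right inverse of norm $O(\eta^{-1}r^{-13})$.
\end{lemma}

\begin{proof}
A variation $\dot\omega$ of the conformal factor moves $(fx,Df\,v)$ by $O(\|\dot\omega\|_{C^2})$. Identify $\xi_{fx}$ with the space of normal Jacobi fields along $\gamma$, and let $J$ be the field given by $v$. If a forcing term $\phi$ is added to the Jacobi equation, then the symplectic product of the resulting change of the final data with a Jacobi field $J'$ is $\pm\int\langle\phi,J'\rangle$. In Fermi coordinates $(t,\nu)$ along $\gamma$, consider three kinds of variation.

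First, $\dot\omega=\vartheta_\cc$ moves $fx$ by a vector on which $|\alpha|$ equals $\int\vartheta_\cc\,dt\ge r$.

Second, $\dot\omega=\vartheta_\cc\langle J'(t),\nu\rangle$ vanishes on $\gamma$, so it moves $fx$ along $\xi$. The forcing term is the normal gradient $\phi=\vartheta_\cc J'$, and $\int\langle\phi,J'\rangle=\int\vartheta_\cc|J'|^2$.

Third, $\dot\omega=\vartheta_\cc\langle J(t),\nu\rangle\langle J'(t),\nu\rangle$ fixes $fx$, and subtracts its normal Hessian from the curvature operator along $\gamma$. The forcing term for $J$ is $\phi=\vartheta_\cc(\langle J,J'\rangle J+|J|^2J')$, and $\int\langle\phi,J'\rangle\ge\int\vartheta_\cc|J|^2|J'|^2$.

We have $\vartheta_\cc=1$ on a time interval of length $r$. On three quarters of this interval, a Jacobi field with unit initial data has norm at least a constant times $r$. So the last two quadratic forms in $J'$ are bounded below by constant multiples of $r^3$ and $r^5$. The three kinds of variation thus give a block triangular map, with entries $O(r^{-2})$ and inverse $O(r^{-13})$.

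Each variation is $\vartheta_\cc$ times a function with bounded derivatives of all orders. Replacing that function by its Taylor polynomial of degree $20$ at $\cc$ changes $\dot\omega$ by $O(r^{19})$ in $C^2$, which preserves the bound on the inverse.
\end{proof}

\subsection{A moment bound}
Condition on the coefficients of all levels other than $n$. In this subsection, an \emph{orbit} is an orbit for some value of the coefficients of level $n$, and the \emph{frozen flow} is the flow for which they vanish. The vector fields of all these flows differ by $O(\eta/r)$.

Let $\ell=\lfloor n^{1/4}\rfloor$. Choose a partition of unity $(\upsilon_a)$ on $X$ with supports of diameter at most $r^2$ and derivatives of order $i$ of size $O(r^{-2i})$, such that a set of diameter $r^2$ meets $O(1)$ supports. A \emph{label} is a sequence of indices $w=(w_i)_{0\le i\ell\le n}$. An orbit $(x_t)$ has label $w$ if $x_{i\ell}\in\operatorname{supp}\upsilon_{w_i}$ for all $i$. Two orbits with the same label stay $r^{3/2}$-close up to time $n$. We put
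\[
\Upsilon_w(x)=\prod_i\upsilon_{w_i}(f^{i\ell}x),\qquad\text{so that}\quad\sum_w\Upsilon_w=1.
\]

We say that $w$ \emph{avoids} a cell $\cc$ if no orbit with label $w$ passes over $B(\cc,6r)$ during $[0,n]$. We say that $w$ \emph{crosses $\cc$ at the integer time $l$} if, during $[0,n]$, every such orbit passes over $B(\cc,2r)$, and is over $B(\cc,6r)$ only at times in $(l,l+1)$. A family of real random variables $(I_w)$ is \emph{local} if $I_w=0$ when no orbit has label $w$, and $I_w$ does not depend on $\beta_\cc$ when $w$ avoids $\cc$. We write $\EE_\cc$ for expectation over $\beta_\cc$ with all other coefficients fixed.

\begin{lemma}\label{lem:moment}
Fix $\lambda>0$. Suppose that for each $n$ we are given $\delta=\delta_n>0$ and $e^{O(n)}$ local families $(I_w)$, each with an interval $W\subset[0,n]$ of length at least $\lambda n$. Suppose that $|I_w|\le1$, and that $|\EE_\cc I_w|\le\delta$ whenever $w$ crosses $\cc$ at a time $l$ with $[l,l+1]\subset W$. Then almost surely, uniformly over these families,
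\[
\Bigl|\sum_wI_w\Bigr|\lesssim e^{hn}\bigl(\delta+e^{-\lambda hn/10}\bigr).
\]
\end{lemma}

\begin{proof}
Fix $\eps>0$ and a small $\rho$. Let $S$ be the least number of $\ell$-tubes of the frozen flow which cover $X$. For each label carried by some orbit choose a representative orbit. We follow it over $[-10\ell,n+10\ell]$ and cut it into \emph{blocks} $[i\ell,(i+1)\ell]$.

Expand $(\sum_wI_w)^{2n}$ as a sum over $2n$-tuples of labels. Call an entry of a tuple \emph{private} if it crosses, during $W$, a cell which all the other entries avoid. Integrating first over these cells shows that a tuple with exactly $j$ non-private entries has expectation of modulus at most $\delta^{2n-j}$. We claim that the number of tuples in which $j$ specified entries are non-private is at most
\begin{equation}\label{eqn:tuples}
e^{2\eps n^2}S^{(2n^2-j\lambda n/10)/\ell}.
\end{equation}
Given this, put $\Xi=S^{n/\ell}\delta+S^{(1-\lambda/10)n/\ell}$. The binomial theorem bounds the $2n$th moment by $(e^{\eps n}\Xi)^{2n}$. So $|\sum_wI_w|>e^{2\eps n}\Xi$ has probability at most $e^{-2\eps n^2}$, which is summable over $n$ and over the families. Since the frozen flow is $o(1)$-close to the actual flow up to time $\ell$, we have $S\le e^{(h+\eps)\ell}$ for large $n$. The lemma then follows from Borel--Cantelli. We prove \eqref{eqn:tuples} in three steps.

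\emph{Step 1: non-private entries are repeated elsewhere.} Consider a non-private entry, with representative $(x_t)$ and geodesic $\gamma$, and a block $[l,l+\ell]\subset W$. We show that $x_l$ is within $r^{1/3}$ of some $x'_t$ or its flip, where $t\in[-2,n+2]$, and either $x'$ represents another entry, or it represents the same entry and $|t-l|\ge1$.

Suppose not. Over the time interval $[0,n]$, cut the other geodesics, and the part of $\gamma$ outside $[l-4,l+4]$, into $O(n^2)$ segments of length at most $1$. If one of these comes within $10r$ of $\gamma(t_1)$ and $\gamma(t_2)$, with $t_1,t_2\in[l+\frac13,l+\frac23]$, then it is parallel to $\gamma$ up to an error $O(r/|t_1-t_2|)$. This forces $|t_1-t_2|=O(r^{2/3})$. As $n^2r^{2/3}\to0$, some point of $\gamma([l+\frac13,l+\frac23])$ is at distance at least $10r$ from all the segments. Moreover $\gamma$ is minimizing on $[l-4,l+4]$. The cell nearest to this point makes the entry private, a contradiction.

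Since $e^{O(\ell)}r^{1/3}\to0$, our block is shadowed within $o(1)$, forwards or backwards, by a \emph{partner} segment of some representative. Suppose that the partner belongs to the same entry, at an offset $a$ with $1\le|a|\le3\ell$. It runs forwards, since otherwise $x_{l+a/2}$ would be close to its own flip. We may then replace $a$ by a multiple of modulus between $3\ell$ and $6\ell$. So in every case we find a partner which lies in at most two blocks, both different from the given one.

\emph{Step 2: describing the tuple at scale $\rho$.} Select each block of the tuple independently with probability $\frac12$. With probability at least $\frac18$, a block from Step 1 is selected and the blocks containing its partner are not. Hence there is a set $\mathcal B$ of at least $j\lambda n/(10\ell)$ blocks whose partners avoid $\mathcal B$.

Record $\mathcal B$. For each block outside $\mathcal B$, record one of the $S$ tubes containing its initial point. For each block in $\mathcal B$, record the direction of its partner, and its position up to a small multiple of $\rho$. Apart from the tubes there are $n^{O(1)}$ choices per block, and $\log n=o(\ell)$. So there are at most $e^{\eps n^2}S^{(2n^2-j\lambda n/10)/\ell}$ records. Each determines all the representatives up to $5\rho$.

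\emph{Step 3: recovering the labels.} It remains to show that at most $e^{\eps n/2}$ labels have a representative within $5\rho$ of a given curve. Cut $[0,n]$ into intervals of length $T\approx n^{2/5}$. On each interval, every orbit is $r^3$-close to a frozen orbit, because $Te^{\Lambda T}\eta/r\ll r^3$. By Lemma \ref{lem:yomdin} for discs of full dimension, if $\rho$ is small then the frozen orbits in question lie in at most $e^{\eps T/4}$ pieces. Each piece can be cut into $r^{-O(1)}$ sets whose frozen orbits stay $r^3$-close during the interval, and each such set allows $e^{O(T/\ell)}$ choices for the corresponding part of the label. Since $\log(1/r)=o(T)$, the bound follows.
\end{proof}

To apply the lemma to all discs at once, we use \emph{polynomial models}. Given $\eps,C_0>0$ and an integer $i_0$, let $q$ be large. On a cube of side $O(e^{-\eps n})$, a map with bounded $C^q$ norm, read in one of finitely many fixed charts, is within $e^{-C_0n}$ in $C^{i_0}$ of a polynomial with bounded coefficients and degree less than $q$. By rounding the Taylor coefficients, we can take this polynomial from a list of size $e^{O(n)}$ which does not depend on $\omega$.

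\subsection{Upper bounds on normal expansion}
At a point where $\pi Dx$ is injective, a disc $x$ in $X$ determines $E=\pi Dx\,\RR^k$, and hence the maps $N_{j,j'}$.

\begin{lemma}\label{lem:normal}
Almost surely, if $h>0$ then there is $c>0$ with the following property. For every rational $\lambda>0$ and every unit $k$-disc $x$, the set
\[
\Bigl\{u:\cn(\pi Dx)\ge e^{-n},\ \max_{0\le j\le j'\le n}\|N_{j,j'}\|\ge e^{\lambda n}\Bigr\}
\]
has deficit $c\lambda n$ at time $n$.
\end{lemma}

\begin{proof}
Where $\cn(\pi Dx)\ge e^{-n}/2$, the orbit and the maps $N_{j,j'}$ are $e^{Cn}$-Lipschitz functions of the $1$-jet of $x$. We may therefore cut $Q$ into $\lesssim1$ cubes, replace $x$ on each by a polynomial model, and lower the threshold to $e^{\lambda n}/2$. Fix the model and $j,j'$. We may assume $j'-j\ge\lambda n/(2\Lambda)$.

Let $I_w=1$ if there is $u$ such that $\pi Dx(u)$ is injective, $\|N_{j,j'}(u)\|>e^{\lambda n}/2$, and the orbit of $x(u)$ has label $w$. Otherwise let $I_w=0$. This family is local. Take $W=[j,j+\lambda n/(4\Lambda)]$, and suppose that $w$ crosses $\cc$ at time $l$ during $W$. At a point $u$ as above, $\|N_{l+1,j'}\|\ge e^{3\lambda n/4}/2$. By Lemma \ref{lem:control}, there is a unit vector $\dot\beta\in\RR^m$ such that the class of $\pi\partial_{\dot\beta}x_{j'}$ in $\xi/E_{j'}$ has norm at least $e^{\lambda n/2}$. The class of $\pi\partial_ux_{j'}$ is zero.

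Apply Lemma \ref{lem:yomdin} to the disc $(u,\beta)\mapsto(x(u),\beta)$ and the map $(x,\beta)\mapsto(f_\beta x,\beta)$, where $\beta=\beta_\cc$ ranges over a cube which we embed in a torus. The points with label $w$ lie in $O(1)$ tubes, and hence in $\lesssim1$ pieces. On each piece, $x_{j'}$ has bounded derivative. So at the points considered, any vector which $D\beta$ sends to $\dot\beta$ has norm at least a constant times $e^{\lambda n/2}$. Thus the $m$th singular value of $D\beta$ is $O(e^{-\lambda n/2})$ there.

By Yomdin's quantitative Sard theorem \cite{Yo1}, for a unit $(k+m)$-disc in $\RR^m$ of sufficiently high class, the image of the set where the $m$th singular value is at most $\delta$ has measure $O(\delta^{1/2})$. Therefore $\EE_\cc I_w\le e^{-\lambda n/5}$ for large $n$. Lemma \ref{lem:moment} gives $\sum_wI_w\lesssim e^{hn-c\lambda n}$ with $c=\min\{1/5,h/(40\Lambda)\}$. The points with a given label form a tube, which completes the proof.
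\end{proof}

Let $\DDD_q$ be the set of framed unit $k$-discs of class $q$ with $|s(0)|\le1$.

\begin{corollary}\label{cor:weights}
Almost surely, if $h_{k-1}<h$ then there is $t_0\in(0,1]$ such that for $0\le t\le t_0$ and $\sigma\in\DDD_q$, the pieces at time $n$ satisfy
\[
\sum_\theta\sup e^{ts_n\circ\theta}\lesssim e^{hn}.
\]
If the sum is restricted to the pieces which meet a set of deficit $\Delta$, it is $\lesssim e^{hn-\Delta/2}$.
\end{corollary}

\begin{proof}
On each piece $s_n$ varies by $O(1)$, and $s_n\le\log\|N_{0,n}\|+O(1)\le\Lambda n+O(1)$. By Lemma \ref{lem:degenerate}, the pieces meeting $\{\cn(\pi Dx)\le e^{-n}\}$ contribute $\lesssim e^{(h-c+t\Lambda)n}$. Sort the other pieces by the value of $\frac1n\log\|N_{0,n}\|$ at their centers, into intervals $[\lambda,\lambda+\eps]$ with $\lambda\ge\eps$, and one further class for values below $\eps$. By Lemma \ref{lem:normal}, each interval contributes $\lesssim e^{(h-c\lambda+t\lambda+t\eps)n}$, and the last class contributes $\lesssim e^{(h+t\eps)n}$. This proves the first bound for $0\le t\le2t_0$, if $2t_0\Lambda\le c$. The second follows by the Cauchy--Schwarz inequality.
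\end{proof}

\section{Proof of Theorem \ref{thm:random}}\label{sec:gap}

We apply Lemma \ref{lem:moment} only countably many times. Fix a metric for which all these applications are valid, and assume $h>0$. Since $h_0=0$, it is enough to fix $1\le k\le d-1$, assume that $h_{k-1}<h$, and prove that $h_k<h$.

\subsection{Weighted volumes}
Let $t$ be a complex number with $t_0/2\le\operatorname{Re}t\le t_0$. For a framed disc $\sigma$ and a function $a\colon Q\to\RR$, define
\[
Z_N(\sigma,a)=e^{-hN}\int_Qa\,e^{ts_N}J_N\,du,
\]
where $J_N$ is the $k$-dimensional Jacobian of $\pi Dx_N$. Adding a constant $s_*$ to $s$ multiplies $Z_N$ by $e^{ts_*}$. Let $\|\cdot\|_\gamma$ be the H\"older norm with exponent $\gamma$, and put
\begin{align*}
\Sup_N&=\sup|Z_N(\sigma,a)|,\\
\Osc_N(\delta)&=\sup|Z_N(\sigma,a)-Z_N(\sigma',a)|.
\end{align*}
The suprema are over $\|a\|_\gamma\le1$ and $\sigma,\sigma'\in\DDD_q$ with $\|\sigma-\sigma'\|_{C^0}\le\delta$. Splitting the integral into the pieces at time $n\le N$ gives
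\begin{equation}\label{eqn:split}
|Z_N(\sigma,a)|\le e^{-hn}\Sup_{N-n}\sum_\theta\|a\circ\theta\|_\gamma\sup e^{(\operatorname{Re}t)s_n\circ\theta}.
\end{equation}

The next result, proved in \S\ref{sec:smoothing}, bounds the oscillation at one scale by the oscillation at a much smaller scale. It is essential that the constants do not depend on $\operatorname{Im}t$.

\begin{proposition}\label{prop:smoothing}
There are $\gamma,c\in(0,1)$ and $C_1,B\ge1$ with the following property. For every integer $G\ge2$ there are integers $A,q,L_*\ge2$ such that, if $L\ge L_*$, $n=AL$ and $N\ge n+L$, then
\[
\Osc_N(e^{-BL})\le e^{-cL}\bigl(\Sup_{N-n}+\Sup_{N-n-L}\bigr)+e^{C_1L}\Osc_{N-n}(e^{-GBL}).
\]
\end{proposition}

\subsection{Exponential decay}

\begin{lemma}\label{lem:decay}
There are a real number $t>0$, an integer $q'$ and $c'>0$ such that $Z_N(\sigma,1)=O(e^{-c'N})$ uniformly in $\sigma\in\DDD_{q'}$.
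\end{lemma}

\begin{proof}
The integrand of $Z_N$ is an $O((1+|t|)e^{CN})$-Lipschitz function of the $1$-jet of $\sigma$. Interpolation gives $\|\sigma-\sigma'\|_{C^1}=O(\|\sigma-\sigma'\|_{C^0}^{1/2})$. So we can fix $G\ge\max\{4,8C_1/c\}$ so large that, for large $L$,
\begin{equation}\label{eqn:terminal}
e^{2C_1L}\Osc_{N'}(e^{-GBL})\le(1+|t|)e^{-L}\qquad\text{whenever }N'\le2L.
\end{equation}
Take $A,q,L_*$ from Proposition \ref{prop:smoothing}, and increase $L_*$ so that $\sum_{L\ge L_*}e^{-cL/4}\le\frac14$.

Given a large $N$, we choose integers $L_0<\dots<L_I$ with
\[
L_i=\lceil L_{i+1}/G\rceil,\qquad L_*\le L_0\le GL_*,\qquad L_I\le N-A\sum_{i\le I}L_i\le2L_I.
\]
To do so, start from $L_I$ and apply the first rule until the value is at most $GL_*$. Increasing $L_I$ by one increases $\sum L_i$ by $O(\log L_I)$, so the last condition can be met. We have $\sum_{i'<i}L_{i'}\le4L_i/G$ and $N\le3AL_I$. Apply Proposition \ref{prop:smoothing} with $L=L_0,\dots,L_I$ in turn, and then \eqref{eqn:terminal}, to get
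\begin{equation}\label{eqn:renewal}
\Osc_N(e^{-BL_0})\le\sum_{i\le I}2e^{-cL_i/2}\max_{N-3AL_i\le N'<N}\Sup_{N'}+(1+|t|)e^{-N/(3A)}.
\end{equation}

Now let $\operatorname{Im}t=T$, where $T$ is defined by $Te^{-GBL_*}=\arccos(-1)$. Given $\sigma\in\DDD_q$, add $\pm e^{-GBL_*}$ to $s$, choosing the sign so as to stay in $\DDD_q$. This multiplies $Z_N(\sigma,a)$ by a negative real number. Hence $\Sup_N\le\Osc_N(e^{-BL_0})$. By \eqref{eqn:renewal} and induction on $N$,
\begin{equation}\label{eqn:top}
\Sup_N=O(e^{-cN/(12A)}),
\end{equation}
uniformly for $t_0/2\le\operatorname{Re}t\le t_0$ and $\operatorname{Im}t=T$.

Consider the rectangle $t_0/2\le\operatorname{Re}t\le t_0$, $|\operatorname{Im}t|\le T$. Let $\varpi>0$ be the harmonic measure of its top side, seen from its center $3t_0/4$, and put $c'=\varpi c/(24A)$. By Corollary \ref{cor:weights} there is $q'\ge q$ such that $Z_N(\sigma,1)=O(e^{c'N})$ on the whole rectangle, for $\sigma\in\DDD_{q'}$. Since $\DDD_{q'}\subset\DDD_q$, we also have \eqref{eqn:top} on the top side. The function $t\mapsto\log|Z_N(\sigma,1)|$ is subharmonic, so at $t=3t_0/4$ it is at most $c'N-2c'N+O(1)$.
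\end{proof}

\subsection{The entropy gap}
Since $Df^n$ preserves $d\alpha|_\xi$, its singular values on $\xi$, in a compatible norm, come in reciprocal pairs. In particular the $d$th largest is at least $1$. The map induced on the quotient by a $k$-plane has norm at least the $(k+1)$st singular value. As $k+1\le d$, there is $c_0>0$ such that
\begin{equation}\label{eqn:symplectic}
\|N_{0,n}\|\ge c_0\qquad\text{for all }n\text{ and all }(x,E).
\end{equation}
This is the only place where we use $k<d$.

Fix $t,q',c'$ from Lemma \ref{lem:decay}, and let $\delta>0$ be small. Let $x$ be a unit $k$-disc in $X$ of class $q>q'$. By Lemma \ref{lem:degenerate}, the set $Q_0=\{\cn(\pi Dx)\le e^{-\delta n}\}$ has deficit $c\delta n$ at time $n$. Off $Q_0$, put $E=\pi Dx\,\RR^k$, and choose locally an orthonormal frame $(z^i)$ of its orthogonal complement in $\xi$. We can cover $Q\setminus Q_0$ by $e^{C'\delta n}$ cubes on which the maps $(x,E,z^i,0)$ rescale to elements of $\DDD_{q'}$, with $C'$ independent of $\delta$ and $q$. By \eqref{eqn:symplectic}, at each point $e^{ts_n}$ is bounded below for at least one $i$. Lemma \ref{lem:decay} therefore gives
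\[
\int_{Q\setminus Q_0}J_n\,du=O(e^{(h-c'+C'\delta)n}).
\]

Consider the pieces $\theta$ at time $n$ which are disjoint from $Q_0$. If $\cn(\pi D(x_n\theta))\ge e^{-\delta n}$ at some point, then the piece contributes at least a constant times $e^{-2k\delta n}$ to this integral, because $\cn(\pi D(x_n\theta))$ is Lipschitz. For small $\delta$ there are $O(e^{(h-c'/2)n})$ such pieces. For each remaining piece, Lemma \ref{lem:degenerate} applies to the whole disc $x_n\theta$, with $\delta n$ in place of $n$.

Altogether, $Q$ has deficit $c''n$ at time $2n$, where $c''>0$ is independent of $x$, $q$ and $\rho$. Hence $h_k\le h-c''/2$, and Theorem \ref{thm:random} is proved.

\section{Proof of Proposition \ref{prop:smoothing}}\label{sec:smoothing}

Write $K=e^L$ and $n=AL$. We first choose $\gamma$, an auxiliary exponent $C_2$, then $C_1$ and $B$. After $G$ is given we choose an integer $p$, and then $A$, $q$ and $L_*$, in that order. Exponents called $C$ do not depend on $B,G,p,A$ or $q$. Factors which are $O(1)$ or polynomial in $n$ are $K^{o(1)}$. Since $q$ is chosen after $A$, a factor hidden in $\lesssim$ can be made smaller than any prescribed positive power of $K$. We take the parameters rational and $B$ an integer, so that there are countably many choices.

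\subsection{Good orbit segments}
Take $\chi$ from Lemma \ref{lem:slow}. A point $u$ of a framed disc is \emph{good} if
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{G1} $\cn(\pi Dx)\ge K^{-1}$, and $\cn(Df^L|E_j)\ge K^\chi$ for $0\le j\le n-L$;
\item\label{G2} $\|N_{j,j'}\|\le K$ and $K^{-3}\le e^{s_j}\le K^3$ for $0\le j\le j'\le n$.
\end{enumerate}
It is \emph{fair} if these inequalities hold up to a bounded factor. At a fair point,
\begin{equation}\label{eqn:expansion}
\cn(Df^{j'-j}|E_j)\ge K^{-C}e^{\chi(j'-j)/2}\qquad(0\le j\le j'\le n).
\end{equation}
Let $\Theta\in[0,1]$ be a cutoff which equals $1$ at good points and is supported on fair points. Specifically, $\Theta$ is a product of $O(n^2)$ factors, one for each inequality. Each is a fixed smooth cutoff of the relevant quantity divided by its threshold. For matrices we use the Hilbert--Schmidt norm, applied to the inverses in \ref{G1}.

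Call a function on a ball of radius $K^{-C}$ \emph{tame} if its derivatives of order $i$ are at most $K^{C(i+1)}$, where $C$ does not depend on $i$. This is required for $i\le q$ in the case of a disc in $\DDD_q$, and up to any fixed order, for large $L$, in the case of polynomial models. Rescaling the variables by a power of $K$ shows that tameness survives a bounded number of products, compositions, derivatives, and inversions of matrices whose inverses are at most $K^C$.

In the next lemma the framed disc and the metric may depend on parameters $\mathbf p$. We assume that $\sigma$ is tame in $P=(u,\mathbf p)$ near the given point, and that $f$ has bounded derivatives in $\mathbf p$. Let $\Pi_P\colon\RR^D\to E_n(P)$ be the composition of the orthogonal projection to $T_{x_n}X$, the map $\pi$, and the orthogonal projection to $E_n$.

\begin{lemma}\label{lem:chart}
Let $P_0$ be fair, and put $\tau(P)=\Pi_{P_0}(x_n(P)-x_n(P_0))$. Then $(\tau,\mathbf p)$ are coordinates near $P_0$, ranging over a ball of radius $K^{-C}$. In this chart all points are fair, and $u$ and all $F^j\sigma$, $0\le j\le n$, are tame. So is $\Theta$, with the loss of one derivative. For a larger $C$, the chart contains every $P$ such that $P$ and all $x_j(P)$ are within $K^{-C}$ of $P_0$ and $x_j(P_0)$.
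\end{lemma}

\begin{proof}
Regard $u$ and the sequence $(F^j\sigma)_{0\le j\le n}$ as unknowns, with the supremum norm. They satisfy the initial condition, the recursion, and the final condition given by $\tau$. We check that the linearized system at $P_0$ has inverse of norm at most $K^C$.

The system is triangular. Solve forwards for the components of $\pi\delta x_j$ normal to $E_j$, using \ref{G2}; the initial condition does not involve $\delta u$, since the disc is framed. Solve backwards for the components in $E_j$, using \eqref{eqn:expansion}. Recover $\delta u$ by \ref{G1}. Solve forwards for the flow components, on which $Df$ acts trivially. Finally solve forwards for $\delta E_j$, $\delta z_j$ and $\delta s_j$. Their propagators from time $j$ to time $j'$ are, respectively,
\begin{equation}\label{eqn:planes}
\delta E\mapsto N_{j,j'}\circ\delta E\circ(Df^{j'-j}|E_j)^{-1},
\end{equation}
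a map of norm at most $\|N_{j,j'}\|e^{s_j-s_{j'}}$, and the identity. All have norm at most $K^C$.

After rescaling by powers of $K$, the implicit function theorem gives a tame solution which is unique in a ball of radius $K^{-C}$. Changing each factor of $N_{j,j'}$ by a sufficiently small power of $K$ changes the product by at most $1$, by \ref{G2}. The other inequalities persist in the same way, so on a smaller ball all points are fair. By the Leibniz rule, an $i$th derivative of $N_{j,j'}$ is a sum of at most $n^i$ terms, each containing at most $i+1$ undifferentiated subproducts. So $N_{j,j'}$ is tame, and hence so is $\Theta$.
\end{proof}

The same use of the Leibniz rule shows that, for $\sigma\in\DDD_q$, the function $\Theta\circ\theta$ is $K^C$-Lipschitz for every piece $\theta$ at a time at least $n$.

\subsection{Discarding bad orbit segments}
Let $\sigma\in\DDD_q$ and $\|a\|_\gamma\le1$. Take a partition of unity on $\RR^k$ consisting of translates of one smooth bump at scale $K^{-1}$. Keep those bumps $\varphi_i$, with centers $u_i$, whose supports lie in $Q$ at distance at least $K^{-1}$ from $\partial Q$. Put $\bar a=\sum_ia(u_i)\varphi_i$. We claim that if $\gamma$ is small, then
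\begin{equation}\label{eqn:discard}
|Z_N(\sigma,a-\Theta\bar a)|\le K^{-c}\Sup_{N-n-L}.
\end{equation}

We use \eqref{eqn:split} at time $n'=n+L$. Consider the set of $u$ at which \ref{G1} fails, or $d(u,\partial Q)\le K^{-1/2}$, or $\|N_{j,j'}\|>K$ for some $j\le j'\le n'$. It has deficit $cL$ at time $n'$, with $c$ independent of $A$. This follows from Lemma \ref{lem:degenerate}, from Lemma \ref{lem:slow} applied with time $L$ to the pieces at each time $j\le n-L$, and from Lemma \ref{lem:normal} with $\lambda=L/n'$. A point outside this set which is not good has $s_j<-3L$ for some $j$, and hence $s_{n'}<-2L$.

Call a piece \emph{bad} if it contains a point of either kind. By Corollary \ref{cor:weights}, and since $\operatorname{Re}t\ge t_0/2$,
\[
\sum_{\theta\text{ bad}}\sup e^{(\operatorname{Re}t)s_{n'}\circ\theta}\lesssim e^{hn'}K^{-c}.
\]
On any piece $(\Theta\bar a)\circ\theta$ is bounded by $1$ and $K^C$-Lipschitz, so $\|(a-\Theta\bar a)\circ\theta\|_\gamma=O(K^{C\gamma})$. We fix $\gamma\le\frac14$ with $C\gamma\le c/2$.

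On the other pieces, $\Theta=1$ and $|a-\bar a|=O(K^{-\gamma})$. Also $\|D(x_n\theta)\|\le1$, so \ref{G1} and \eqref{eqn:expansion} give $\|D\theta\|\le K^Ce^{-\chi n/2}\le K^{-2}$ when $A$ is large. Since $\|a-\bar a\|_\gamma=O(K^\gamma)$, we get $\|(a-\bar a)\circ\theta\|_\gamma=O(K^{-\gamma})$. Using Corollary \ref{cor:weights} again proves \eqref{eqn:discard}, with a smaller $c$.

\subsection{Reduction to jets at time $n$}
Let $\kappa=K^{-C_2}$. For $u\in\operatorname{supp}(\Theta\varphi_i)$, write $u(\tau)$ for the point with coordinate $\tau$ in the chart centered at $u$, and put
\[
\Gamma_u(\tau)=F^n\sigma(u(\kappa\tau)),\qquad\tau\in E_n(u),\quad|\tau|\le k.
\]
If $C_2$ is large, the $i$th derivative of $\Gamma_u$ is at most $K^{-i}$ for $1\le i\le q$. So $\Gamma_u$ belongs to $\DDD_q$ once we choose an orthonormal basis of $E_n(u)$ and subtract $s_n(u)$ from the last coordinate.

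Fix a smooth radial function $b\ge0$, supported in $|\tau|<\frac12$, with integral $1$. Define $b_u(u')=\kappa^{-k}b(\tau)$ if $u'=u(\kappa\tau)$, and $b_u=0$ elsewhere. Put
\[
\tilde a(u')=\int(\Theta\bar a)(u)\,b_u(u')J_n(u)\,du,\qquad\psi(u)=\kappa^{-k}Z_{N-n}(\Gamma_u,b).
\]
By Fubini's theorem,
\begin{equation}\label{eqn:fubini}
Z_N(\sigma,\tilde a)=e^{-hn}\int\Theta\bar a\,\psi J_n\,du.
\end{equation}

We compare $\tilde a$ with $\Theta\bar a$. All $u$ which contribute to $\tilde a(u')$ have orbits $K^C\kappa$-close to that of $u'$, so by Lemma \ref{lem:chart} they lie in a single chart together with $u'$. In that chart,
\begin{gather*}
\Pi_u(x_n(u')-x_n(u))=\tau(u')-\tau(u)+O(K^C\kappa^2),\\
J_n\,du=(1+O(K^C\kappa))\,d\tau,\qquad(\Theta\bar a)(u)=(\Theta\bar a)(u')+O(K^C\kappa),
\end{gather*}
with $C$ independent of $C_2$. Hence $|\tilde a-\Theta\bar a|\le K^C\kappa$. On each piece at time $n'$ this difference is $K^C\kappa^{-1}$-Lipschitz, so its H\"older norm there is at most $K^C\kappa^{1/2}$. We fix $C_2$ so that this is at most $K^{-2}$. By \eqref{eqn:split}, the bound \eqref{eqn:discard} then holds with $\tilde a$ in place of $\Theta\bar a$, after decreasing $c$.

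Extend $\Gamma_u$ to a neighborhood of $0$ in $\RR^D$ by composing with the orthogonal projection to $E_n(u)$, and let $\jet(u)$ be its jet of order $GB$ at $0$. This includes the value $F^n\sigma(u)$, and lies in a ball of radius $O(L)$ in a Euclidean space whose dimension depends only on $GB$ and the embeddings. Suppose that two such jets, coming from any discs in $\DDD_q$, are within $K^{-GB-1}$ of each other. Then the two planes have orthonormal bases which are $O(K^{-GB-1})$-close, and by Taylor's theorem the corresponding discs are $K^{-GB}$-close. Thus, for two such points $u,u'$,
\begin{equation}\label{eqn:psi}
|\psi(u)-\psi(u')|\le K^C\Osc_{N-n}(K^{-GB}),\qquad|\psi(u)|\le K^C\Sup_{N-n}.
\end{equation}
We fix $C_1$ larger than this $C$ by $2$.

Choose a partition of unity $(\Phi_\nu)$ on the space of jets, with supports of diameter at most $K^{-GB-1}$. We can arrange that the $\Phi_\nu$ are $K^{C_3}$-Lipschitz and that at most $K^{C_3}$ of them are relevant, where $C_3$ depends on $GB$ but not on $A$. Define
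\[
V_{i,\nu}(\sigma)=e^{-hn}\int\varphi_i\,\Theta\,\Phi_\nu(\jet)J_n\,du.
\]
These quantities do not involve $t$, $a$ or $N$.

\begin{lemma}\label{lem:key}
If $B$ is large enough, then for every $G$ and for $A$, $q$ and $L$ successively large enough, any $\sigma,\sigma'\in\DDD_q$ with $\|\sigma-\sigma'\|_{C^0}\le K^{-B}$ satisfy
\[
\sum_{i,\nu}|V_{i,\nu}(\sigma)-V_{i,\nu}(\sigma')|\le K^{-B/5}.
\]
\end{lemma}

We first show how this gives the proposition. For each $\nu$, let $\psi_\nu$ be the value of $\psi$ at some point of $\sigma$ or $\sigma'$ whose jet lies in $\operatorname{supp}\Phi_\nu$, and let $\psi_\nu=0$ if there is none. We have $e^{-hn}\int J_n\lesssim1$ by Lemma \ref{lem:yomdin}. So \eqref{eqn:fubini} and \eqref{eqn:psi} give
\[
\Bigl|Z_N(\sigma,\tilde a)-\sum_{i,\nu}a(u_i)\psi_\nu V_{i,\nu}(\sigma)\Bigr|\le K^{C_1-1}\Osc_{N-n}(K^{-GB}).
\]
The same holds for $\sigma'$, with its own $\tilde a$. By Lemma \ref{lem:key} the two sums differ by at most $K^{C_1-B/5}\Sup_{N-n}$. Taking $B\ge5C_1+5$ and using \eqref{eqn:discard} proves Proposition \ref{prop:smoothing}.

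\subsection{Proof of Lemma \ref{lem:key}}
On the support of $\varphi_i$, use a bundle chart of $\xi$ to represent $\sigma$ by the pair $(x,\zeta)$, where $\zeta=e^sz$, and likewise for $\sigma'$. Consider the family
\[
(x,\zeta)+yK^{B/2}\bigl((x',\zeta')-(x,\zeta)\bigr),\qquad|y|\le1.
\]
Given $q_1$, interpolation shows that it is bounded in $C^{q_1}$ if $q$ is large.

Any pair $(x,\zeta)$ determines a framed disc, with $E=\pi Dx\,\RR^k$ and with $e^sz$ the component of $\zeta$ orthogonal to $E$, wherever $\pi Dx$ is injective and $\zeta\notin E$. The cutoff $\Theta$ vanishes near the other points. So we obtain functions $V_{i,\nu}(y)$, whose values at $0$ and at $y_*=K^{-B/2}$ are the ones we must compare.

For a function $V$ of $y$, let $\EEE(V)$ be the error at $y_*$ of Lagrange interpolation with the $p$ nodes $jK^{-B/4}$, $0\le j<p$. That is,
\[
\EEE(V)=V(y_*)-\sum_{j=0}^{p-1}l_jV(jK^{-B/4}),
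\]
where $l_0=1+O(K^{-B/4})$ and $l_j=O(K^{-B/4})$ for $j\ge1$. By Lemma \ref{lem:yomdin}, $\sum_{i,\nu}V_{i,\nu}(y)\lesssim K^k$. If $B\ge40k$, it is therefore enough to prove that
\begin{equation}\label{eqn:goal}
|\EEE(V_{i,\nu})|\le K^{-C_4},\qquad\text{where }C_4=C_3+k+B.
\end{equation}

The integrand of $V_{i,\nu}(y)$ is an $e^{C'n}$-Lipschitz function of the jet of order $GB+1$ of $(x,\zeta)$, where $C'$ does not depend on $q_1$. So if $q_1$ is large, we may replace the two coefficients of our affine family in $y$ by polynomial models, at the cost of an error $O(e^{-n})$. For each of the $e^{O(n)}$ choices of the models and of $i,\nu$, define
\[
V_w(y)=\int\Upsilon_w(x)\,\varphi_i\,\Theta\,\Phi_\nu(\jet)J_n\,du,\qquad I_w=\EEE(V_w).
\]
These make sense for every metric in the family \eqref{eqn:model}. The family $(I_w)$ is local, and $\sum_wI_w=e^{hn}\EEE(V_{i,\nu})$. By Lemma \ref{lem:yomdin}, $|I_w|\le K$.

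\begin{lemma}\label{lem:parts}
If $B$ is large enough, then for every $G$ and for $p$, $A$ and $L$ successively large enough, we have $|\EE_\cc I_w|\le K^{-C_4-1}$ whenever $w$ crosses $\cc$ at a time $l\le n/2-1$.
\end{lemma}

Given this, Lemma \ref{lem:moment} applied to $I_w/K$, with $W=[0,n/2]$, yields
\[
|\EEE(V_{i,\nu})|\lesssim K^{-C_4-1}+Ke^{-hn/20}.
\]
For large $A$ this proves \eqref{eqn:goal}, and hence Lemma \ref{lem:key}.

\subsection{Proof of Lemma \ref{lem:parts}}
Fix all coefficients except $\beta=\beta_\cc$, and let $P=(u,y,\beta)$. We construct a vector field along which $y$ increases at unit speed, while $\beta$ compensates so that $\jet$ hardly changes.

We work in the charts $(\tau,y,\beta)$ of Lemma \ref{lem:chart}, centered at points where $\Upsilon_w\varphi_i\Theta\ne0$. Since $K^{-1}\ll r$, the orbits in such a chart pass over $B(\cc,3r)$, and are over $B(\cc,5r)$ only during $(l,l+1)$. Thus only the step from $l$ to $l+1$ depends on $\beta$, and $\pi$ does not depend on $\beta$ at $x_0$ or $x_n$.

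Call a quantity \emph{tiny} if it is at most $K^{C'}e^{-c'n}$, where $C',c'>0$ may depend on $GB$ but not on $A$. By interpolation, a tame function which is tiny on a ball of radius $K^{-C}$ has tiny derivatives of each fixed order.

\emph{Step 1: the first half of the orbit hardly depends on $\tau$.} The vector $\pi\partial_\tau x_j\in E_j$ is the preimage of $\pi\partial_\tau x_n$, so by \eqref{eqn:expansion} it is tiny for $j\le3n/4$. Then $\partial_\tau u$ is tiny by \ref{G1}. Solving forwards as in Lemma \ref{lem:chart} shows that $\partial_\tau F^j\sigma$ is tiny for $j\le3n/4$.

Let $v_j=Df^{j-n}(e^{s_n}z_n)\in\xi_{x_j}$. Write $Df(e^{s_i}z_i)=e^{s_{i+1}}z_{i+1}+a_i$, with $a_i\in E_{i+1}$. Then
\[
v_j=e^{s_j}z_j-\sum_{i=j}^{n-1}(Df^{i+1-j}|E_j)^{-1}a_i.
\]
By \eqref{eqn:expansion} and the Leibniz rule, $v_j$ is tame. Also $|v_j|\ge e^{s_j}\ge K^{-4}$. For $j\le n/2$, the terms with $i+1>3n/4$ are tiny, and the others have tiny $\tau$-derivative. So $\partial_\tau v_j$ is tiny for $j\le n/2$.

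\emph{Step 2: the vector field.} In the variables $(u,y,\beta)$, let $U_0$ be the unique vector field with $U_0y=1$, $U_0\beta=0$ and $\Pi_PU_0x_n=0$ at each $P$. In a chart, $U_0$ is $\partial_y$ plus a tame multiple of $\partial_\tau$. By Step 1, $U_0(x_{l+1},v_{l+1})$ is tame and has tiny $\tau$-derivative.

Let $\LLL$ be the derivative of $(f_\beta x_l,Df_\beta v_l)$ with respect to $\beta$, with $(x_l,v_l)$ held fixed. By Lemma \ref{lem:control}, it has a right inverse of norm at most $K^C$. Put
\[
\Omega=-\LLL^*(\LLL\LLL^*)^{-1}U_0(x_{l+1},v_{l+1}),\qquad U=U_0+\Omega\cdot\partial_\beta,
\]
where $\partial_\beta$ is taken with $(u,y)$ fixed. Then $\Omega$ is tame and $\partial_\tau\Omega$ is tiny. The definition of $U$ does not depend on the chart. By construction $Ux_j=0$ for all $j>l$. In particular $U\tau=0$, so in a chart $U=\partial_y+\Omega\cdot\partial_\beta$, with $\tau$ now held fixed.

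\emph{Step 3: $U\jet$ is tiny.} Since $Ux_j=0$ for $j>l$, the variation $UE_{l+1}$ is propagated to time $n$ by \eqref{eqn:planes}. So $UE_n$ is tiny.

Write $v_0=\zeta+\pi Dx\,\mathbf c$ with $\mathbf c\in\RR^k$. Along a curve tangent to $U$, let $\tilde v_0=\zeta+\pi Dx\,\tilde{\mathbf c}$, where $\tilde{\mathbf c}$ has initial value $\mathbf c$ and derivative $U_0\mathbf c$, and let $\tilde v_j=Df^j\tilde v_0$. The derivative of $(x_j,\tilde v_j)$ equals $U_0(x_j,v_j)$ for $j\le l$. By the choice of $\Omega$ it vanishes for $j>l$. Now $e^{s_n}z_n$ is the component of $\tilde v_n$ orthogonal to $E_n$, so its derivative is tiny. Thus $U(F^n\sigma)$ is tiny throughout the chart.

Fix $P$, and consider the constant vector field $U_P=\partial_y+\Omega(P)\cdot\partial_\beta$ in the chart. On the slice through $P$ where only $\tau$ varies, $U_P-U$ is tiny. So $U_P(F^n\sigma)$ is tiny on this slice, together with its $\tau$-derivatives. This says that the $\tau$-jet of $F^n\sigma$ has tiny derivative along $U$ at $P$. Finally, $\jet$ is obtained from that jet by a smooth formula with derivative at most $K^{C'}$, because $\Pi_P$ is a smooth function of $F^n\sigma(P)$. Hence $U\jet$ is tiny.

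\emph{Step 4: change of variables.} Give each slice $\{y=\text{const}\}$ the measure $d\mathrm{vol}=J_n\,du\,d\beta$. In a chart, its density with respect to $d\tau\,d\beta$ is tame and close to $1$. Let $H$ be the product of $\Upsilon_w\varphi_i\Theta$ and the probability density of $\beta$. It is tame, and $\EE_\cc V_w(y)$ is the integral of $H\Phi_\nu(\jet)$ over the slice at $y$.

Let $\Psi_y$ be the flow of $U$ from the slice at $0$ to the slice at $y$, for $0\le y\le pK^{-B/4}$. If $B$ is large, a flow line through a point of $\{H\ne0\}$ stays in one chart for all these times. Let $\mathcal O$ be the set of initial points of these flow lines. For each $\beta$, the corresponding points of $X$ lie in a single tube, so $\mathrm{vol}(\mathcal O)\le K$ by Lemma \ref{lem:yomdin}. Changing variables gives
\[
\EE_\cc V_w(y)=\int_{\mathcal O}H_y\,\Phi_\nu(\jet\circ\Psi_y)\,d\mathrm{vol},
\]
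where $H_y$ is the product of $H\circ\Psi_y$ and the Jacobian of $\Psi_y$. The function $H_y$ is tame in $y$.

By Step 3, replacing $\jet\circ\Psi_y$ by $\jet$ causes a tiny error. After this replacement only $H_y$ depends on $y$, so the $p$th derivative of the integral is at most $K^{C(p+1)}$. The remainder formula for Lagrange interpolation gives
\[
|\EE_\cc I_w|=O\bigl(K^{C(p+1)-pB/4}+K^{C'}e^{-c'AL}\bigr).
\]
If $B\ge8C+4$, the first term is at most $K^{-p}$. Choosing $p\ge C_4+2$, and then $A$ large, proves Lemma \ref{lem:parts}. This completes the proof of Proposition \ref{prop:smoothing}.

\section{Proof of Theorem \ref{thm:gap}}\label{sec:spr}

Let $g$ be any smooth metric with $h_{d-1}<h$. If $\mu$ is ergodic for the flow, then its ergodic components for a time-$T$ map all have the same entropy and exponents. We may therefore apply results stated for ergodic measures of diffeomorphisms.

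\subsection{Hyperbolicity and openness}
The exponents of $\mu$ on $TX$ are $\pm\lambda_1,\dots,\pm\lambda_d$ and $0$, with $\lambda_1\ge\dots\ge\lambda_d\ge0$. Buzzi's Ruelle--Newhouse inequality \cite[\S6.1]{Bu} bounds the entropy $h_\mu$ by $h_k$ plus the sum of the positive exponents after the first $k$. With $k=d-1$ it gives
\[
\lambda_d\ge h_\mu-h_{d-1}.
\]
So every ergodic $\mu$ with $h_\mu>h_{d-1}$ is hyperbolic, with $d$-dimensional bundles $E^s,E^u\subset\xi$.

By Katok's theorem \cite{Ka}, in its version for flows \cite{LiY}, the entropy of such a measure is approximated by that of hyperbolic horseshoes. These persist under perturbation, with continuously varying entropy. So $h$ is lower semicontinuous at $g$, which together with upper semicontinuity gives \ref{IV}. Since $h_{d-1}$ is upper semicontinuous in the $C^\infty$ topology \cite[\S5.3]{Bu}, the set $\UUU$ is open.

\subsection{Strong positive recurrence}
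Take $c,\chi$ from Lemma \ref{lem:slow} with $k=d$.

\begin{lemma}\label{lem:measure}
For every $\delta>0$ there are an integer $T$ and $h_*\in(h_{d-1},h)$ such that every ergodic $\mu$ with $h_\mu>h_*$ gives measure at most $\delta$ to the set
\[
\mathcal B=\{x:\cn(Df^T|E^u(x))\le e^{\chi T}\}.
\]
\end{lemma}

\begin{proof}
Let $\eps=c\delta/4$. By Lemmas \ref{lem:yomdin} and \ref{lem:slow}, we can fix $q$ and $T\ge1/\eps$ with the following property. Every framed unit $d$-disc has at most $e^{(2h+\eps)T}$ pieces at time $2T$, and at most $e^{(2h+\eps-c)T}$ of them contain a point with $\cn(Df^T|E)\le e^{\chi T}$. Repeat this subdivision $j$ times. The points at which the inequality holds in at least $\delta j$ of the $j$ stages lie in at most
\[
2^je^{(2h+\eps-c\delta)Tj}\le e^{2Tj(h-\eps)}
\]
pieces. Each is parametrized so that all its iterates up to time $2Tj$ are $1$-Lipschitz.

Suppose that $\mu$ is hyperbolic and $\mu(\mathcal B)>\delta$. By the ergodic theorem for $f^{2T}$, there are $j_0$ and a set of positive measure whose points visit $\mathcal B$ at least $\delta j$ times in $j$ steps, for all $j\ge j_0$. This set has positive conditional measure in almost every local unstable manifold from a set of positive measure. Such a manifold is smooth and tangent to $\xi$, so it can be cut into framed unit discs for which $E$ is the tangent plane. At typical points this plane is $E^u$.

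By \cite[\S7.2]{LY}, the conditional measure of a typical unstable Bowen ball decays at an exponential rate which tends to $h_\mu$ as its radius tends to $0$. So covering our set by pieces as above requires at least $e^{2Tj(h_\mu-o(1))}$ of them. Hence $h_\mu\le h-\eps$, and any $h_*<h$ greater than both $h-\eps$ and $h_{d-1}$ will do.
\end{proof}

Applying the lemma to the image of $\mu$ under the flip, and using invariance, shows that the set $\{\|Df^T|E^s\|\ge e^{-\chi T}\}$ also has measure at most $\delta$. Let $\mathcal B'$ be its union with $\mathcal B$. Consider the points which, for every $j\ge1$, visit $\mathcal B'$ at most $\sqrt\delta j$ times in their first $j$ iterates under $f^T$, and likewise under $f^{-T}$. By the maximal ergodic inequality, they form a set of measure at least $1-4\sqrt\delta$. For such a point $x$, and for $t\ge0$ and $a\in\RR$, both $\|Df_t|E^s(f_ax)\|$ and $\|Df_{-t}|E^u(f_ax)\|$ are at most
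\[
C(T)\exp\bigl(-\chi t+2(\chi+\Lambda)\sqrt\delta\,(|a|+t)\bigr).
\]
Given $\eps>0$, choose $\delta\le1/64$ with $2(\chi+\Lambda)\sqrt\delta\le\min\{\eps,\chi/2\}$. Then the Pesin block with constants $(\chi/2,\eps,C(T))$ has measure at least $\frac12$ for every ergodic $\mu$ with $h_\mu>h_*$. This proves \ref{I}.

\subsection{Finiteness and closed geodesics}
We use the following known results for smooth flows without fixed points.
\begin{enumerate}
\item If $\eps$ is small compared with $\chi$, the ergodic measures which charge a given Pesin block belong to finitely many homoclinic classes \cite[Proposition 5.2]{BCLLY}.
\item A homoclinic class of hyperbolic measures contains at most one measure of maximal entropy, and this measure is Bernoulli up to a period \cite[Corollary 1.2]{LMN}, \cite[Corollary 1.6]{BCLLY}.
\item If $h>0$ and there is a hyperbolic measure of maximal entropy, then for some $C>0$ and all large $T$ there are at least $Ce^{hT}/T$ prime closed orbits of period at most $T$ \cite{ALP}, \cite[Theorem 1.4]{BCLLY}.
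\end{enumerate}
An ergodic measure of maximal entropy exists \cite{Ne}. By \ref{I}, all such measures are hyperbolic and charge a common Pesin block, with $\eps$ as small as we please. So (1) and (2) give \ref{II}, and (3) gives \ref{III}. This completes the proof of Theorem \ref{thm:gap}, and hence of Theorem \ref{thm:main}.

\end{document}
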